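# THE POISSON BOUNDARY OF SUPER-BROWNIAN MOTION AND EXTREME X-HARMONIC FUNCTIONS

Claude

*Autonomous unpublished manuscript*

We identify the Poisson boundary of super-Brownian motion in a bounded Lipschitz domain. For quadratic branching, in every dimension, the tail $\sigma$-field of the exit measures from relatively compact subdomains is generated by the exit measure from the domain itself. It follows that every bounded $X$-harmonic function is a Poisson integral, and that almost all of Dynkin's kernels $H^\nu$ are extreme. The same conclusions hold for $(1+\beta)$-stable branching in star-shaped domains.

**1. Introduction and statement of results.** The subject of this work is the boundary theory of super-Brownian motion in a domain of $\mathbb R^d$. Dynkin introduced $X$-harmonic functions, the analogue for superprocesses of harmonic functions, and raised the problem of identifying the corresponding boundary (see the Epilogue of [3], and [4, 5]). We solve the measure-theoretic form of this problem by showing that the Poisson boundary is the space of exit measures. As an application we prove that the natural Poisson kernel of the superprocess consists of extreme functions.

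Throughout, $D$ is a bounded Lipschitz domain in $\mathbb R^d$, with $d\ge2$. We write $\mathcal M(E)$ for the space of finite measures on $E$. If $O$ is open, $\mathcal M_c(O)$ consists of the finite measures with compact support in $O$. Let $\beta\in(0,1]$, and let $X$ be super-Brownian motion with branching mechanism $\psi(u)=u^{1+\beta}$, started from $\mu$ under $\mathbb P_\mu$. Its exit measure from an open set $O\subset D$ is denoted by $X^O$. All three theorems below are stated under either one of the following assumptions.

(A) $\beta=1$.

(B) $0<\beta\le1$, and $\lambda\overline D\subset D$ for every $\lambda\in(0,1)$.

Up to a translation, (B) covers all bounded convex domains.

A Borel function $H:\mathcal M_c(D)\to[0,\infty]$ is *$X$-harmonic* if

$$H(\mu)=\mathbb E_\mu[H(X^O)]\qquad\text{for every open }O\Subset D\text{ and every }\mu\in\mathcal M_c(O).\tag{1.1}$$

It is *extreme* if every $X$-harmonic function dominated by $H$ is a constant multiple of $H$. By the Markov property, the *Poisson integral* $\mu\mapsto\mathbb E_\mu[f(X^D)]$ of a Borel function $f\ge0$ is $X$-harmonic.

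Fix smooth domains $D_1\Subset D_2\Subset\cdots$ whose union is $D$, and set

$$\mathcal T=\bigcap_{n\ge1}\sigma(X^{D_k},\,k\ge n).$$

Our main result identifies this $\sigma$-field.

THEOREM 1.1. *For every $\mu\in\mathcal M_c(D)$, the $\sigma$-fields $\mathcal T$ and $\sigma(X^D)$ coincide up to $\mathbb P_\mu$-null sets.*

It is easy to see that $X^D$ is $\mathcal T$-measurable. The content of the theorem is that the manner in which $X^{D_n}$ approaches $X^D$ carries no further information.

Fix a nonzero $\mu_0\in\mathcal M_c(D_1)$. Let $\omega_\mu$ and $\omega^n_\mu$ be the laws of $X^D$ and $X^{D_n}$ under $\mathbb P_\mu$, and set $\omega=\omega_{\mu_0}$ and $\omega^n=\omega^n_{\mu_0}$.

THEOREM 1.2 (Fatou theorem and Poisson representation). *Let $H$ be $X$-harmonic, with $H(\mu_0)<\infty$. There is a Borel function $f\ge0$ on $\mathcal M(\partial D)$, unique up to $\omega$-null sets, such that for every $\mu\in\mathcal M_c(D)$,*

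$$\lim_{n\to\infty}H(X^{D_n})=f(X^D),\qquad\mathbb P_\mu\text{-a.s.}$$

*Moreover $H(\mu)\ge\mathbb E_\mu[f(X^D)]$, with equality if $H$ is bounded. The Poisson integral is a bijection from the nonnegative elements of $L^\infty(\omega)$ onto the bounded $X$-harmonic functions.*

We turn to extreme functions. The measures $\omega_\mu$ are absolutely continuous with respect to $\omega$, and Dynkin's kernels are the densities

$$H^\nu(\mu)=\frac{d\omega_\mu}{d\omega}(\nu),\qquad H^\eta_n(\mu)=\frac{d\omega^n_\mu}{d\omega^n}(\eta),$$

the second being defined for $\mu\in\mathcal M_c(D_n)$. We take jointly Borel versions such that $H^\nu$ is $X$-harmonic for $\omega$-a.e. $\nu$. Their construction is recalled in Section 5.

THEOREM 1.3. (i) *For every $\mu\in\mathcal M_c(D)$, $H_n^{X^{D_n}}(\mu)$ converges to $H^{X^D}(\mu)$, $\mathbb P_{\mu_0}$-a.s. and in $L^1(\mathbb P_{\mu_0})$.*

(ii) *For $\omega$-a.e. $\nu$, the function $H^\nu$ is extreme.*

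Let us compare these statements with earlier work, which mostly concerns $\beta=1$. Dynkin [4, 5] decomposed $X$-harmonic functions into extreme ones, and represented an extreme function as a limit of kernels $H_n^{\eta_n}$. Salisbury and Verzani [15, 16] studied the $X$-harmonic functions that arise when the exit measure is conditioned to hit given boundary points or sets. The closest results are those of Salisbury and Sezer [13, 14]. They constructed an $X$-harmonic version of $H^\nu$, described the process conditioned on $X^D=\nu$, and proved that almost every $H^\nu$ is finite when $D$ is smooth. To our knowledge, the extremality of these kernels and the representation of all bounded $X$-harmonic functions were open in every dimension $d\ge2$, even for a ball.

Our method has a parallel in the work of Le Gall and Mytnik [11]. For a domain of class $C^2$ they proved that

$$\langle X^D,g\rangle=\langle\mu,P_Dg\rangle+\int_0^\infty\!\!\int_DP_Dg(x)\,M(ds,dx),\tag{1.2}$$

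where $P_D$ is the classical Poisson operator and $M$ is the martingale measure of $X$. A boundary quantity thus becomes a sum over the branching events inside $D$. The size of such a sum is given by a Green potential, and a boundary layer of width $\varepsilon$ has a potential of order $\varepsilon^2$.

We apply the same boundary layer estimate to another sum over branching events, namely a log-likelihood ratio. We push $X^D$ a distance $\delta$ back into $D$, and ask how well the result imitates an earlier exit measure. Each branching event that matters at this scale adds $O(\delta^2)$ to the relative entropy. When $\beta=1$, the Green potential shows that there are $O(\delta^{-2})$ such events. The entropy therefore stays bounded, and this turns out to be enough. In the setting of [11], Theorem 1.1 says that the stochastic integrals in (1.2) generate $\mathcal T$.

REMARK 1.1. We do not classify all extreme functions, since we say nothing about those for which $f=0$ in Theorem 1.2. We also leave open the case $\beta<1$ in domains that do not satisfy (B).

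REMARK 1.2. Some assumption on $D$ is necessary. Let $\beta=1$ and $d\in\{2,3\}$, and let $D$ be the unit ball without its center. The function $u(x)=(4-d)|x|^{-2}$ solves $\frac12\Delta u=u^2$, so $H(\mu)=e^{-\langle\mu,u\rangle}$ is bounded and $X$-harmonic, and $H(\delta_x)\to0$ as $x\to0$. But $X^D$ is also the exit measure from the full ball. By Lemma 2.4 below, a nonzero bounded Poisson integral has a positive limit along $\delta_x$ as $x\to0$. Hence $H$ is not a Poisson integral.

A few conventions will be used. The letters $c$ and $C$ stand for positive constants that may change from one line to the next. We write $\mathcal K(P\,|\,Q)$ for relative entropy, $\phi_*\mu$ for the image of $\mu$ under a map $\phi$, and $\mathrm{Poi}(\lambda)$ for a Poisson point measure with intensity $\lambda$. Convergence in $\mathcal M_c(O)$ means weak convergence with supports eventually contained in a fixed compact subset of $O$.

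Section 2 collects estimates and facts about exit measures. Section 3 gives a criterion for Theorem 1.1 and checks it under (B). Section 4 checks it under (A). Theorems 1.2 and 1.3 are derived in Section 5. The comparison of two transition kernels that is used in Section 4 is carried out in the Appendix.

**2. Preliminaries.**

2.1. *Estimates for the Green function and the large solution.* Call a domain $O$ *$\kappa$-admissible* if $\operatorname{diam}O\le1/\kappa$ and if $B(y,r)\setminus O$ contains a ball of radius $\kappa r$ whenever $y\in\partial O$ and $0<r\le\operatorname{diam}O$. Every bounded Lipschitz domain is $\kappa$-admissible for some $\kappa$. All boundary points of an admissible domain are regular. In this subsection $O$ is $\kappa$-admissible, $\rho(x)=\operatorname{dist}(x,O^c)$, and constants depend only on $d$, $\beta$ and $\kappa$.

Let $\xi$ be Brownian motion started from $x$ under $\Pi_x$, and let $\zeta$ be its exit time from $O$. For a locally bounded $V\ge0$, the Green function $G^V_O$ of $\frac12\Delta-V$ in $O$ is the kernel of the operator

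$$G^V_Of(x)=\Pi_x\Big[\int_0^\zeta e^{-\int_0^tV(\xi_s)\,ds}f(\xi_t)\,dt\Big].\tag{2.1}$$

We write $G_O=G_O^0$. The boundary layer estimate used in the proof of Proposition 2.1 of [11] remains true here:

$$G_O\mathbb 1_{\{\rho\le r\}}\le Cr^2,\qquad r>0.\tag{2.2}$$

Indeed, we may assume that $r\le\operatorname{diam}O$. A Brownian motion started in $\{\rho\le r\}$ is then outside $O$ at time $r^2$ with probability at least $c$. By the strong Markov property, the finite supremum $m$ of the left-hand side of (2.2) satisfies $m\le r^2+(1-c)m$.

For a continuous $g\ge0$ on $\partial O$, let $v_g$ be the unique nonnegative solution of

$$\tfrac12\Delta v=v^{1+\beta}\ \text{ in }O,\qquad v=g\ \text{ on }\partial O.$$

As the constant $n$ tends to infinity, $v_n$ increases to a solution $u=u_O$ which tends to $\infty$ at $\partial O$. It satisfies

$$c\rho^{-2/\beta}\le u\le C\rho^{-2/\beta},\qquad\rho\,|\nabla u|+\rho^2|\nabla^2u|\le Cu.\tag{2.3}$$

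The upper bound on $u$ is the Keller–Osserman estimate. For the lower bound, let $r=\rho(x)$, and choose a ball $B(y,\kappa r)\subset O^c$ with $|x-y|\le2r$. Let $w$ solve the equation in $\{\kappa<|z|<3\}$, with value $1$ on the inner sphere and $0$ on the outer one. The maximum principle in $O\cap B(y,3r)$ gives

$$u(x)\ge r^{-2/\beta}w((x-y)/r)\ge cr^{-2/\beta}.$$

The bounds on the derivatives follow from interior estimates [9].

LEMMA 2.1. *Set $W=(1+\beta)u^\beta$. Let $w\in C^2(O)$ satisfy $0\le w\le u$ and $f:=Ww-\frac12\Delta w\ge0$. Then $w=G^W_Of$.*

PROOF. By the Riesz decomposition, $w=G^W_Of+h$, where $\frac12\Delta h=Wh$ and $0\le h\le u$. By (2.3), $|\nabla u|^2\le Cu^{2+\beta}$. Therefore, for small $\varepsilon>0$,

$$\tfrac12\Delta(u^{1+\varepsilon})\le(1+C\varepsilon)\,u^\beta u^{1+\varepsilon}\le Wu^{1+\varepsilon}.$$

Since $h/u^{1+\varepsilon}$ tends to $0$ at $\partial O$, the maximum principle gives $h=0$. $\square$

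Taking $w=u$ in the lemma, we see that

$$R_O(x,dz)=\frac{\beta}{u(x)}\,G^W_O(x,z)\,u(z)^{1+\beta}\,dz\tag{2.4}$$

is a probability kernel on $O$.

2.2. *Exit measures.* We use two classical facts [1, 2, 3]. First, if $O\subset D$ is admissible, $\mu\in\mathcal M_c(O)$ and $g\ge0$ is continuous, then

$$\mathbb E_\mu[e^{-\langle X^O,g\rangle}]=e^{-\langle\mu,v_g\rangle}.\tag{2.5}$$

Second, the Markov property holds: if $Y\ge0$ is a measurable function of $(X^{O'},\,O'\supset O)$, then

$$\mathbb E_\mu[\,Y\mid X^{O''},\,O''\subset O\,]=\mathbb E_{X^O}[Y].\tag{2.6}$$

We also have $\mathbb E_\mu[\langle X^O,1\rangle]=\langle\mu,1\rangle$. Thus $\langle X^{D_n},1\rangle$ is a nonnegative martingale, and it is almost surely bounded. The following lemma is well known.

LEMMA 2.2. *Under $\mathbb P_\mu$, $X^D$ is almost surely equal to a $\mathcal T$-measurable random measure.*

PROOF. Let $g\ge0$ be continuous on $\partial D$, and set $Y=e^{-\langle X^D,g\rangle}$. Given $X^{D_1},\dots,X^{D_n}$, the first two moments of $Y$ are $e^{-\langle X^{D_n},v_g\rangle}$ and $e^{-\langle X^{D_n},v_{2g}\rangle}$, where the solutions are taken in $D$. The conditional variance of $Y$ is therefore at most

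$$\langle X^{D_n},1\rangle\sup_{\partial D_n}|2v_g-v_{2g}|,$$

which tends to $0$ in $L^1$. Hence the martingale $e^{-\langle X^{D_n},v_g\rangle}$ converges a.s. to $Y$. It remains to let $g$ run through a countable dense family. $\square$

2.3. *The first branching point.* Let $O\subset D$ be admissible and let $u=u_O$. Under $\mathbb P_{\delta_x}$, the random measure $X^O$ is infinitely divisible and vanishes with probability $e^{-u(x)}>0$. By the canonical representation of infinitely divisible random measures [10], it is compound Poisson. Thus there is a probability kernel $\pi_x$ from $O$ to $\mathcal M(\partial O)$ such that

$$\int e^{-\langle\eta,g\rangle}\,\pi_x(d\eta)=1-\frac{v_g(x)}{u(x)}.\tag{2.7}$$

By (2.5), under $\mathbb P_\mu$ the measure $X^O$ is distributed as a sum of independent measures with laws $\pi_{x_i}$, where the $x_i$ are the atoms of $\mathrm{Poi}(u\mu)$.

Introduce the probability generating function

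$$\Phi(s)=\beta^{-1}\big((1-s)^{1+\beta}-1+(1+\beta)s\big)=\sum_{k\ge2}p_ks^k.$$

Note that $\Phi(s)=s^2$ when $\beta=1$. The next lemma is the first step of the backbone decomposition, which goes back to [7, 6] and, for exit measures, to [15, 16]. The symbol $*$ denotes convolution of laws on $\mathcal M(\partial O)$.

LEMMA 2.3. *For every $x\in O$,*

$$\pi_x=\int R_O(x,dz)\sum_{k\ge2}p_k\,\pi_z^{*k}.$$

PROOF. The function $w=u-v_g$ satisfies $0\le w\le u$ and

$$\tfrac12\Delta w=u^{1+\beta}-(u-w)^{1+\beta}=Ww-\beta u^{1+\beta}\,\Phi(w/u).$$

Lemma 2.1 gives $w/u=R_O[\Phi(w/u)]$. By (2.7), this is the Laplace transform of the asserted identity. $\square$

Absolute continuity results such as (i) below are due to Evans and Perkins [8] and, for exit measures, to Mselati [12].

LEMMA 2.4. (i) *If $\mu,\mu'\in\mathcal M_c(O)$ and $\mu'\ne0$, then $\mathbb P_\mu(X^O\in\cdot)\ll\mathbb P_{\mu'}(X^O\in\cdot)$.*

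(ii) *If $\mu_k\to\mu$ in $\mathcal M_c(O)$, then $\mathbb P_{\mu_k}(X^O\in\cdot)\to\mathbb P_\mu(X^O\in\cdot)$ in total variation. In particular, bounded $X$-harmonic functions are continuous on $\mathcal M_c(D)$.*

PROOF. Set $\lambda_\mu=\int\mu(dx)\,u(x)R_O(x,\cdot)$. By Lemma 2.3, the law of $X^O$ is the image of the law of $\mathrm{Poi}(\lambda_\mu)$ under a Markov kernel that does not depend on $\mu$. The measure $\lambda_\mu$ is finite and has a Lebesgue density, which is strictly positive if $\mu\ne0$. This gives (i).

By Scheffé's lemma, $x\mapsto u(x)R_O(x,\cdot)$ is continuous from $O$ into $L^1(O)$. Hence $\lambda_{\mu_k}\to\lambda_\mu$ in total variation, and the same holds for the Poisson laws. For the last assertion, use (1.1) with $O=D_n$ and $n$ large. $\square$

**3. A criterion for tail measurability.** For $p,q\in[0,1]$, let $h(p,q)$ be the relative entropy of the Bernoulli law with parameter $p$ with respect to the one with parameter $q$. We need two standard inequalities. If $Y$ takes values in $[0,1]$, then

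$$h(E_P[Y],E_Q[Y])\le\mathcal K(P\,|\,Q).\tag{3.1}$$

Furthermore,

$$p\log\frac1q+(1-p)\log\frac1{1-q}\le\log2+h(p,q).\tag{3.2}$$

PROPOSITION 3.1. *Suppose that, for every $X$-harmonic function $H$ with values in $[0,1]$, there are a constant $C$ and Borel functions $f_\delta:\mathcal M(\partial D)\to[0,1]$, $0<\delta<\delta_0$, with the following property. For every $\mu\in\mathcal M_c(D)$, there are measures $\mu_\delta$, converging to $\mu$ in $\mathcal M_c(D)$ as $\delta\to0$, such that*

$$h\big(\mathbb E_\mu[f_\delta(X^D)],\,H(\mu_\delta)\big)\le C\langle\mu,1\rangle.\tag{3.3}$$

*Then the conclusion of Theorem 1.1 holds.*

PROOF. Let $A\in\mathcal T$ and set $H(\eta)=\mathbb P_\eta(A)$. By (2.6), $H$ is $X$-harmonic. By Lévy's zero-one law, $H(X^{D_n})\to\mathbb 1_A$, $\mathbb P_\mu$-a.s. Take the functions $f_\delta$ associated with $H$, and let $\delta$ tend to $0$ along a fixed sequence.

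For $\eta\in\mathcal M_c(D)$, set

$$\Theta(\eta)=1\wedge\frac{\log2+C\langle\eta,1\rangle}{-\log\big(H(\eta)\wedge(1-H(\eta))\big)},$$

with $\Theta(\eta)=0$ if $H(\eta)\in\{0,1\}$. Lemma 2.4 gives $H(\eta_\delta)\to H(\eta)$. Hence (3.2) and (3.3) imply

$$\limsup_{\delta\to0}\ \mathbb E_\eta\big[\,|f_\delta(X^D)-\mathbb 1_{\{H(\eta)>1/2\}}|\,\big]\le\Theta(\eta).$$

Apply this with $\eta=X^{D_n}$, and set $A_n=\{H(X^{D_n})>1/2\}$. By the Markov property and Fatou's lemma, for all large $n$,

$$\limsup_{\delta\to0}\ \mathbb E_\mu\big[\,|f_\delta(X^D)-\mathbb 1_A|\,\big]\le\mathbb P_\mu(A\triangle A_n)+\mathbb E_\mu[\Theta(X^{D_n})].$$

The total masses $\langle X^{D_n},1\rangle$ are a.s. bounded, and $H(X^{D_n})$ tends to $0$ or $1$. So the right-hand side tends to $0$ as $n\to\infty$. Thus $\mathbb 1_A$ is an $L^1$ limit of functions of $X^D$. The reverse inclusion is Lemma 2.2. $\square$

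Under (B) the criterion follows from a dilation, as in the classical theory of Hardy spaces.

PROOF OF THEOREM 1.1 UNDER (B). Let $\lambda=1-\delta$. Define $S_\lambda\mu$ as $\lambda^{2/\beta}$ times the image of $\mu$ under $x\mapsto\lambda x$. If $v$ solves $\frac12\Delta v=v^{1+\beta}$ in $\lambda D$, then $\lambda^{2/\beta}v(\lambda\,\cdot)$ solves it in $D$. By (2.5), the law of $S_\lambda X^D$ under $\mathbb P_\mu$ is therefore the law of $X^{\lambda D}$ under $\mathbb P_{S_\lambda\mu}$.

Set $f_\delta(\nu)=H(S_\lambda\nu)$ and $\mu_\delta=S_\lambda\mu$. Since $\lambda D\Subset D$, (1.1) gives $\mathbb E_\mu[f_\delta(X^D)]=H(\mu_\delta)$. Thus (3.3) holds with $C=0$. $\square$

**4. Quadratic branching in Lipschitz domains.** In this section $\beta=1$. Constants depend only on $D$, and $\delta>0$ is small enough in terms of $D$. A general domain has no inward dilation, so we use a diffeomorphism and estimate the resulting error.

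LEMMA 4.1. *There is a smooth compactly supported vector field $b$ on $\mathbb R^d$ such that $B(x+\delta b(x),c\delta)\subset D$ for every $x\in\overline D$ and every small $\delta$.*

PROOF. Since $D$ is Lipschitz, we can cover $\partial D$ by open sets $U_1,\dots,U_m$ and find unit vectors $e_i$ such that $B(x+te_i,ct)\subset D$ for all small $t>0$ and all $x\in\overline D$ in a neighborhood of $\overline U_i$. Choose smooth functions $\chi_i\ge0$ with compact support in $U_i$, whose sum equals $1$ near $\partial D$. Set $b=\sum_i\chi_ie_i$.

If $x\in\overline D$ is near $\partial D$, go from $x$ to $x+\delta b(x)$ by the successive steps $\delta\chi_i(x)e_i$, keeping the longest one for the end. Every step stays in $\overline D$, and the last one has length at least $\delta/m$. This gives the claim. For $x$ away from $\partial D$ it is obvious. $\square$

The map $\theta(x)=x+\delta b(x)$ is a diffeomorphism of $\mathbb R^d$. Set

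$$O=\theta(D),\qquad\widetilde O=\theta^{-1}(D),\qquad\phi=\theta\circ\theta.$$

Then $O\Subset D\Subset\widetilde O$ and $\phi(\widetilde O)=O$. Both $\phi$ and $\phi^{-1}$ are within $C\delta$ of the identity in $C^2$ norm. The domains $O$ and $\widetilde O$ are $\kappa$-admissible with $\kappa$ independent of $\delta$. If $\tilde\rho$ denotes the distance to the complement of $\widetilde O$, Lemma 4.1 gives

$$\tilde\rho\ge c\delta\qquad\text{on }\overline D.\tag{4.1}$$

Write $u=u_O$, $\tilde u=u_{\widetilde O}$ and $\widetilde G=G^{2\tilde u}_{\widetilde O}$. We consider two probability kernels on $\widetilde O$:

$$\widetilde R=R_{\widetilde O},\qquad R'(x,B)=R_O(\phi(x),\phi(B)).$$

The next lemma bounds the cost of one branching event. It is proved in the Appendix.

LEMMA 4.2. *For every $x\in\widetilde O$,*

$$\Big|\log\frac{u(\phi(x))}{\tilde u(x)}\Big|\le C\delta,\tag{4.2}$$

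$$\mathcal K\big(\widetilde R(x,\cdot)\,\big|\,R'(x,\cdot)\big)\le C\delta^2.\tag{4.3}$$

We now introduce a system of particles in $\widetilde O$, each of which is either active or frozen. It starts from a finite configuration $\Xi_0$ of active particles, listed in some measurable order. At each step we remove the oldest active particle, located at $x$ say. We draw a point $z$ from $\widetilde R(x,\cdot)$ and place two particles at $z$. These are active if $z\in D$ and frozen otherwise. When no active particle remains, the configuration no longer changes.

Let $\Xi_k$ be the point measure of all particles after $k$ steps, and let $N$ be the total number of steps. For $\nu\in\mathcal M(\overline D)$, let $\mathbf P_\nu$ be the law of the system when $\Xi_0=\mathrm{Poi}(\tilde u\nu)$.

LEMMA 4.3. *From any finite initial configuration, $N<\infty$ a.s. For every $\nu\in\mathcal M(\overline D)$,*

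$$\mathbf E_\nu[N]\le\langle\nu,\tilde u\rangle+2\big\langle\nu,G_{\widetilde O}(\tilde u^2\mathbb 1_D)\big\rangle\le C\delta^{-2}\langle\nu,1\rangle.\tag{4.4}$$

PROOF. The number $N$ equals the number of initial particles plus twice the number of drawn points that fall in $D$. Starting from one particle at $x$, the expected number of such points is at most

$$\sum_{n\ge1}2^{n-1}\widetilde R^n(x,D)=\frac1{\tilde u(x)}\sum_{n\ge0}(\widetilde G\,2\tilde u)^n\,\widetilde G(\tilde u^2\mathbb 1_D)(x)\le\frac1{\tilde u(x)}\,G_{\widetilde O}(\tilde u^2\mathbb 1_D)(x).$$

Here $2\tilde u$ acts by multiplication. The equality is (2.4), and the inequality follows by iterating the resolvent identity $G_{\widetilde O}=\widetilde G+\widetilde G\,2\tilde u\,G_{\widetilde O}$.

By (2.3) and (4.1), $\tilde u\le C\delta^{-2}$ on $\overline D$. Splitting $D$ into dyadic layers and using (2.2), we get

$$G_{\widetilde O}(\tilde u^2\mathbb 1_D)\le C\sum_{j\ge0}(2^j\delta)^{-4}\,G_{\widetilde O}\mathbb 1_{\{\tilde\rho\le2^{j+1}c\delta\}}\le C\sum_{j\ge0}(2^j\delta)^{-2}\le C\delta^{-2}.$$

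Both assertions follow. $\square$

The Green potential in (4.4) is the squared $\mathbb L^2$ norm, in the sense of [11], of the integrand $\tilde u\mathbb 1_D$ for super-Brownian motion in $\widetilde O$. The next lemma shows that the final configuration $\Xi_N$ can be simulated from the exit measure alone.

LEMMA 4.4. *Let $\mu\in\mathcal M_c(D)$. For every bounded Borel function $F$,*

$$\mathbf E_\mu[F(\Xi_N)]=\mathbb E_\mu\big[\mathbf E_{X^D}[F(\Xi_N)]\big].$$

PROOF. It is enough to consider $F(\Xi)=\prod_{z\in\Xi}s(z)$, where $s:\widetilde O\to(0,1]$ is continuous and atoms are counted with multiplicity. Let $q(x)$ be the expectation of $F(\Xi_N)$ when the system starts from one active particle at $x\in\widetilde O$. Set $v=\tilde u(1-q)\ge0$. The exponential formula for Poisson measures gives

$$\mathbf E_\nu[F(\Xi_N)]=e^{-\langle\nu,v\rangle},\qquad\nu\in\mathcal M(\overline D).$$

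Conditioning on the first step, we find

$$\tilde uq=\widetilde G\big(\tilde u^2(q^2\mathbb 1_D+s^2\mathbb 1_{\widetilde O\setminus D})\big).$$

The right-hand side is a finite potential of a locally bounded function. Hence $v$ is continuous in $\widetilde O$, and in particular on $\overline D$. In $D$ we have $\frac12\Delta(\tilde uq)=2\tilde u^2q-\tilde u^2q^2$, and therefore

$$\tfrac12\Delta v=\tilde u^2(1-q)^2=v^2.$$

So $v$ is the solution in $D$ with boundary values $v|_{\partial D}$. Formula (2.5) gives $e^{-\langle\mu,v\rangle}=\mathbb E_\mu[e^{-\langle X^D,v\rangle}]$, which is the desired identity. $\square$

PROOF OF THEOREM 1.1 UNDER (A). We check the hypothesis of Proposition 3.1. Let $H$ be $X$-harmonic with values in $[0,1]$, and let $\pi_x$ be the kernel (2.7) of the domain $O$. For a finite point measure $\Xi=\sum_{i\le k}\delta_{x_i}$ on $O$, define

$$\widehat H(\Xi)=\int H\,d(\pi_{x_1}*\cdots*\pi_{x_k}),$$

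with $\widehat H(0)=H(0)$. This makes sense because $\partial O$ is a compact subset of $D$. The compound Poisson representation, (1.1) and Lemma 2.3 give

$$E[\widehat H(\mathrm{Poi}(u\eta))]=H(\eta),\qquad\eta\in\mathcal M_c(O),\tag{4.5}$$

$$\widehat H(\Xi+\delta_x)=\int R_O(x,dz)\,\widehat H(\Xi+2\delta_z),\qquad x\in O.\tag{4.6}$$

Define

$$f_\delta(\nu)=\mathbf E_\nu[\widehat H(\phi_*\Xi_N)],\qquad\nu\in\mathcal M(\partial D).$$

Let $\mu\in\mathcal M_c(D)$ and set $\mu_\delta=\phi_*\mu\in\mathcal M_c(O)$. Then $\mu_\delta\to\mu$ in $\mathcal M_c(D)$. By Lemma 4.4,

$$\mathbb E_\mu[f_\delta(X^D)]=\mathbf E_\mu[\widehat H(\phi_*\Xi_N)].\tag{4.7}$$

Let $\mathbf Q_\mu$ be the law of a second particle system. It follows the same rules, but it uses the kernel $R'$ and starts from $\mathrm{Poi}((u\circ\phi)\mu)$. Under $\mathbf Q_\mu$, the measure $\phi_*\Xi_0$ is Poisson with intensity $u\mu_\delta$. By (4.6), $\widehat H(\phi_*\Xi_k)$ is a martingale. Hence (4.5) gives

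$$E_{\mathbf Q_\mu}[\widehat H(\phi_*\Xi_k)]=H(\mu_\delta),\qquad k\ge0.\tag{4.8}$$

Let $\mathcal K_k$ be the relative entropy of $\mathbf P_\mu$ with respect to $\mathbf Q_\mu$, both restricted to the history of the first $k$ steps. With $a=(u\circ\phi)/\tilde u$, the entropy formula for Poisson laws and (4.2) yield

$$\mathcal K_0=\int(a-1-\log a)\,\tilde u\,d\mu\le C\delta^2\langle\mu,\tilde u\rangle.$$

By the chain rule for relative entropy and (4.3), $\mathcal K_{k+1}-\mathcal K_k\le C\delta^2\,\mathbf P_\mu(N>k)$. Lemma 4.3 now shows that, for every $k$,

$$\mathcal K_k\le C\delta^2\big(\langle\mu,\tilde u\rangle+\mathbf E_\mu[N]\big)\le C\langle\mu,1\rangle.$$

Together with (3.1) and (4.8), this gives

$$h\big(\mathbf E_\mu[\widehat H(\phi_*\Xi_k)],\,H(\mu_\delta)\big)\le C\langle\mu,1\rangle.$$

Let $k\to\infty$. Since $N<\infty$, $\mathbf P_\mu$-a.s., and $h$ is lower semicontinuous, (4.7) gives (3.3). $\square$

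REMARK 4.1. For $\beta<1$, the bound corresponding to (4.4) is of order $\delta^{-2/\beta}$, which the factor $\delta^2$ no longer compensates. This is why (B) is assumed in that case.

**5. Poisson representation and extreme functions.** Set $\mathcal G_n=\sigma(X^D;\,X^{D_k},\,k\ge n)$. If $\mu\in\mathcal M_c(D_n)$, Lemma 2.4(i) and the Markov property show that

$$\mathbb P_\mu=H_n^{X^{D_n}}(\mu)\,\mathbb P_{\mu_0}\qquad\text{on }\mathcal G_n.\tag{5.1}$$

PROOF OF THEOREM 1.2. Under $\mathbb P_{\mu_0}$, $H(X^{D_n})$ is a nonnegative martingale. Its limit is $\mathcal T$-measurable, so by Theorem 1.1 it equals $f(X^D)$ for some Borel $f\ge0$. This determines $f$ up to $\omega$-null sets. The event $\{\lim_kH(X^{D_k})=f(X^D)\}$ belongs to every $\mathcal G_n$. By (5.1), it has probability one under every $\mathbb P_\mu$.

Fatou's lemma gives $H(\mu)\ge\mathbb E_\mu[f(X^D)]$. If $H$ is bounded, dominated convergence gives equality, and $f$ can be taken bounded.

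Conversely, let $H$ be the Poisson integral of a bounded $f\ge0$. By (5.1), $H$ depends only on the class of $f$ in $L^\infty(\omega)$. Lévy's theorem and Lemma 2.2 give $H(X^{D_n})\to f(X^D)$ a.s. Thus the correspondence is one-to-one. $\square$

For completeness, we recall how an $X$-harmonic version of $H^\nu$ is obtained (compare [13]). Let $j(\mu,\nu)$ be a jointly Borel version of $(d\omega_\mu/d\omega)(\nu)$, and set

$$j_n(\mu,\nu)=\mathbb E_\mu[j(X^{D_n},\nu)],\qquad\mu\in\mathcal M_c(D_n).$$

By the Markov property, $j_n(\mu,\cdot)$ is again a density of $\omega_\mu$, and $j_n(\cdot,\nu)$ satisfies (1.1) for all $O\Subset D_n$. By Fubini's theorem, for $\omega$-a.e. $\nu$ and every $n$, we have $j_{n+1}(\cdot,\nu)=j(\cdot,\nu)$, $\omega^n$-a.e. For such $\nu$, Lemma 2.4(i) gives

$$j_{n+1}(\mu,\nu)=\mathbb E_\mu[j_{n+1}(X^{D_n},\nu)]=j_n(\mu,\nu)\qquad\text{for every }\mu\in\mathcal M_c(D_n).$$

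These functions therefore fit together into an $X$-harmonic function $H^\nu$. On the exceptional set of $\nu$ we put $H^\nu=1$.

PROOF OF THEOREM 1.3. (i) By (5.1), $H_n^{X^{D_n}}(\mu)$ is a reversed martingale under $\mathbb P_{\mu_0}$, for $n$ large. It converges a.s. and in $L^1$ to a $\mathcal T$-measurable limit. By Theorem 1.1, this limit is a function of $X^D$. Since $\sigma(X^D)\subset\mathcal G_n$, its conditional expectation given $X^D$ is $H^{X^D}(\mu)$. The two variables therefore coincide.

(ii) Under $\mathbb P_{\mu_0}$, the pair $(X^{D_n},X^D)$ has law $H^\nu(\eta)\,\omega^n(d\eta)\,\omega(d\nu)$. Set

$$\Delta_n(\mu,\nu)=\int\big|H_n^\eta(\mu)-H^\nu(\mu)\big|\,H^\nu(\eta)\,\omega^n(d\eta).$$

Part (i) says that $\int\Delta_n(\mu,\nu)\,\omega(d\nu)\to0$. By Fatou's lemma, for every $\mu$ and for $\omega$-a.e. $\nu$,

$$H^\nu(\mu)<\infty\qquad\text{and}\qquad\liminf_{n\to\infty}\Delta_n(\mu,\nu)=0.\tag{5.2}$$

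By Fubini's theorem, $\omega$-a.e. $\nu$ has the following three properties: $H^\nu$ is $X$-harmonic; $H^\nu(\mu_0)=1$; and, for every $m$, (5.2) holds for $\omega^m$-a.e. $\mu$.

Fix such a $\nu$, and let $H'\le H^\nu$ be $X$-harmonic. For every $\mu$ and all large $n$, (1.1) gives

$$H'(\mu)=\int H_n^\eta(\mu)\,H'(\eta)\,\omega^n(d\eta),\qquad H'(\mu_0)=\int H'(\eta)\,\omega^n(d\eta)\le1.$$

If $\mu$ satisfies (5.2), it follows that

$$|H'(\mu)-H'(\mu_0)H^\nu(\mu)|\le\liminf_{n\to\infty}\Delta_n(\mu,\nu)=0.$$

Thus $H'=H'(\mu_0)H^\nu$, $\omega^m$-a.e., for every $m$. An arbitrary $\mu\in\mathcal M_c(D)$ belongs to some $\mathcal M_c(D_m)$, and then $\omega^m_\mu\ll\omega^m$. Integrating the last identity with respect to $\omega^m_\mu$ gives $H'(\mu)=H'(\mu_0)H^\nu(\mu)$, with the convention $0\cdot\infty=0$. $\square$

## APPENDIX

PROOF OF LEMMA 4.2. Let $\rho$ denote the distance to $O^c$, and write $G=G^{2u}_O$. We begin with (4.2). By the chain rule and (2.3),

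$$\big|\tfrac12\Delta(u\circ\phi)-(u\circ\phi)^2\big|\le C\delta\,(|\nabla^2u|+|\nabla u|)\circ\phi\le C_1\delta\,(u\circ\phi)^2.$$

Thus $(1+C_1\delta)\,u\circ\phi$ is a supersolution of $\frac12\Delta v=v^2$ in $\widetilde O$ that tends to $\infty$ at the boundary. It dominates every solution with bounded boundary values, and hence dominates $\tilde u$. Exchanging the roles of the two domains gives the opposite bound, and (4.2) follows.

To prove (4.3), fix $x\in\widetilde O$ and set $r=\tilde\rho(x)$ and $F=G(\phi(x),\cdot)$. Off its pole, $F$ is a positive solution of $\frac12\Delta F=2uF$. By (2.3), Harnack's inequality and the Schauder estimates [9],

$$s(y)|\nabla F(y)|+s(y)^2|\nabla^2F(y)|\le CF(y),\qquad s(y):=\rho(y)\wedge|y-\phi(x)|.\tag{A.1}$$

We first modify $\phi$ so that it is a translation near $x$. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $B(x,r/8)$ and to $0$ outside $B(x,r/4)$, with $|\nabla^k\chi|\le Cr^{-k}$ for $k=1,2$. Set

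$$\phi^x(z)=\phi(z)+\chi(z)\big(\phi(x)+z-x-\phi(z)\big).$$

The expression in parentheses vanishes at $x$, and its first and second derivatives are bounded by $C\delta$. Consequently,

$$|\nabla\phi^x-I|\le C\delta,\qquad|\nabla^2\phi^x|\le\frac{C\delta}{\tilde\rho}\ \text{ in }\widetilde O,\qquad|\phi^x(z)-\phi(z)|\le C\delta|z-x|\,\mathbb 1_{B(x,r/4)}(z).\tag{A.2}$$

So $\phi^x$ is a diffeomorphism of $\mathbb R^d$ with bi-Lipschitz constant at most $2$. It agrees with $\phi$ outside $B(x,r/4)$, and therefore maps $\widetilde O$ onto $O$.

Set $w=F\circ\phi^x$. For $z\in B(x,r/4)\setminus\{x\}$, on the segment joining $\phi(z)$ to $\phi^x(z)$ we have $s\ge c|z-x|$ and $\rho\ge cr$. Hence (A.1), (A.2), (2.3) and (4.2) give, for all $z\in\widetilde O\setminus\{x\}$,

$$\Big|\log\frac{w(z)}{G(\phi(x),\phi(z))}\Big|\le C\delta,\qquad\Big|\log\frac{u(\phi^x(z))}{\tilde u(z)}\Big|\le C\delta.\tag{A.3}$$

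On $B(x,r/8)$ the map $\phi^x$ is a translation, so that $\frac12\Delta w=2(u\circ\phi^x)w-\delta_x$ there. Outside this ball we have $s\circ\phi^x\ge c\tilde\rho$. The chain rule, (A.1) and (A.2) then give

$$\big|\tfrac12\Delta w-2(u\circ\phi^x)w\big|\le C\delta\,\tilde\rho^{-2}w.$$

Using (A.3) and the lower bound in (2.3), we conclude that, in the sense of distributions in $\widetilde O$,

$$\tfrac12\Delta w=Vw-\delta_x,\qquad\text{with }|V-2\tilde u|\le C_2\delta\,\tilde u.$$

Moreover $w$ tends to $0$ at $\partial\widetilde O$. The maximum principle, applied to differences in which the Dirac masses cancel, yields

$$G_{\widetilde O}^{(2+C_2\delta)\tilde u}(x,\cdot)\le w\le G_{\widetilde O}^{(2-C_2\delta)\tilde u}(x,\cdot).\tag{A.4}$$

We now give (A.4) a probabilistic form. Let $\xi$ be Brownian motion, let $\zeta$ be its exit time from $\widetilde O$, and set $A_t=\int_0^t\tilde u(\xi_s)\,ds$. Define the law of a pair $(T,Z)$ by

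$$E[\Psi(T,Z)]=\frac1{\tilde u(x)}\,\Pi_x\Big[\int_0^\zeta e^{-2A_t}\,\tilde u(\xi_t)^2\,\Psi(A_t,\xi_t)\,dt\Big].$$

By (2.1) and (2.4), this is a probability law, and $Z$ has law $\widetilde R(x,\cdot)$. For every $\lambda<1$,

$$E[e^{\lambda T}\mid Z]=\frac{G_{\widetilde O}^{(2-\lambda)\tilde u}(x,Z)}{\widetilde G(x,Z)}.\tag{A.5}$$

Since $\frac32\tilde u\cdot\tilde u-\frac12\Delta\tilde u=\frac12\tilde u^2$, the positive supersolution $\tilde u$ dominates $G_{\widetilde O}^{3\tilde u/2}(\frac12\tilde u^2)$. This means that

$$E[e^{T/2}]\le2.\tag{A.6}$$

Let $e^{\ell}$ be the density of $R'(x,\cdot)$ with respect to $\widetilde R(x,\cdot)$. By (2.4),

$$e^{\ell(z)}=\frac{\tilde u(x)}{u(\phi(x))}\,\frac{u(\phi(z))^2}{\tilde u(z)^2}\,|\det\nabla\phi(z)|\,\frac{G(\phi(x),\phi(z))}{\widetilde G(x,z)}.$$

Hence (4.2) and (A.3) give $|\ell-\log(w/\widetilde G(x,\cdot))|\le C\delta$. Set $S=C_3\delta(1+T)$, with $C_3$ large enough. From (A.4), (A.5) and Jensen's inequality we get

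$$-E[S\mid Z]\le\ell(Z)\le\log E[e^S\mid Z].$$

The quantity $e^t-1-t$ is at most $t^2$ for $t\le0$, and at most $(e^t-1)^2$ for $t\ge0$. A second use of Jensen's inequality therefore gives

$$e^{\ell(Z)}-1-\ell(Z)\le E[(e^S-1)^2\mid Z].$$

Finally, $E[e^{\ell(Z)}]=1$, so that

$$\mathcal K\big(\widetilde R(x,\cdot)\,\big|\,R'(x,\cdot)\big)=E[e^{\ell(Z)}-1-\ell(Z)]\le E[S^2e^{2S}]\le C\delta^2.$$

The last bound follows from (A.6) as soon as $2C_3\delta\le1/4$. No constant depends on $x$, and the proof is complete. $\square$
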